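\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Conjecture}{Conjecture}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cN}{\mathcal N}
\newcommand{\bH}{\mathbf H}
\newcommand{\ns}[1]{{}^{*}#1}
\DeclareMathOperator{\Sim}{Sim}
\DeclareMathOperator{\SO}{SO}

\title{Monochromatic dilates of Ramsey sets in a fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a $k$-point set $X$ is Ramsey if and only if every finite coloring of the Euclidean space of dimension $k2^{k+1}$ contains monochromatic isometric copies of all sufficiently large dilates of $X$. The number of colors is arbitrary, and no measurability is assumed.
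\end{abstract}

\section{Introduction}

Which shapes survive when a Euclidean space is split into finitely many arbitrary parts? For a pair of points in the plane this is the Hadwiger--Nelson problem, whose answer was recently narrowed down to six or seven colors~\cite{OAIplane}. For larger configurations the question goes back to Erd\H os, Graham, Montgomery, Rothschild, Spencer, and Straus~\cite{E1,E3}, and it has been studied in two regimes. In the first one, the space is fixed and there are only a few colors. Their conjecture on monochromatic triangles in the two-colored plane belongs here, as does its max-norm counterpart, which Natalchenko and Sagdeev~\cite{NS} settled for all non-degenerate triangles.

In the second regime, the number of colors is arbitrary. A finite set $X\subset\R^d$ is \emph{Ramsey} if for every $r$ there is an $n$ such that every $r$-coloring of $\R^n$ contains a monochromatic isometric copy of $X$. Examples include boxes~\cite{E1}, non-degenerate simplices~\cite{FR}, regular polygons and Platonic solids~\cite{Kriz}. Every Ramsey set lies on a sphere~\cite{E1}. P\'alv\"olgyi~\cite{Pal} disproved the converse, and OpenAI~\cite{OAIramsey} then gave an algebraic characterization, by which all subtransitive sets and all sets of at most five points on a circle are Ramsey. The dimension in the definition has to grow with $r$, because finitely many colors suffice to avoid any given distance in $\R^n$. However, this obstruction concerns a single scale. Is it the only reason why the dimension must grow?

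For measurable colorings, a long line of work says that it is. Furstenberg, Katznelson, and Weiss~\cite{FKW}, see also~\cite{FM}, proved that a measurable planar set of positive upper density realizes all sufficiently large distances. In higher dimensions, Bourgain~\cite{Bou} obtained all large dilates of a simplex, and Lyall and Magyar~\cite{LM} those of a product of simplices. Very recently, Magyar and Sun~\cite{MS} did the same for every spherical set. Much less is known about arbitrary colorings. Gallai's theorem provides some monochromatic dilate of $X$, but it does not let us prescribe the scale. Even the existence of a monochromatic odd distance in every finite coloring of the plane is a recent theorem of Davies~\cite{Dodd}. For pairs of points, one can now pass from arbitrary colorings to measurable ones~\cite{Dmeas,KKV,OAIplane}. No such reduction can work for all spherical sets, as the example from~\cite{Pal} shows.

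In this paper, we answer the question for all Ramsey sets and all colorings. To state the result, define the \emph{density} of an arbitrary set $E\subset\R^n$ by
\[
d^*(E)=\inf_F\ \sup_{x\in\R^n}\ \frac{|\{v\in F: x+v\in E\}|}{|F|},
\]
where $F$ ranges over non-empty finite multisets in $\R^n$. This is the upper Banach density of the discrete group $\R^n$. Replacing $F$ with $F+F'$ does not increase the supremum, so $d^*$ is subadditive. In particular, every finite coloring has a class of positive density.

\begin{Theorem}\label{main}
Let $X$ be a Ramsey set of $k$ points, and let $n\ge k2^{k+1}$. For every $E\subset\R^n$ with $d^*(E)>0$, there is a $\lambda_0$ such that $E$ contains an isometric copy of $\lambda X$ for every real $\lambda\ge\lambda_0$.
\end{Theorem}

For example, in every finite coloring of $\R^{128}$, one of the colors contains squares of all sufficiently large side lengths. To our knowledge, this was not known in any dimension. If $E$ is measurable, then averaging over $x$ shows that $d^*(E)$ is at least its usual upper density. So for Ramsey sets, Theorem~\ref{main} contains the large-dilates theorem of~\cite{MS}.

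The hypothesis on $X$ cannot be weakened. This is a short consequence of the characterization in~\cite{OAIramsey}, which the proof of Theorem~\ref{main} does not use.

\begin{Theorem}\label{converse}
Let $X$ be a set of $k$ points that is not Ramsey. Then every $\R^n$ has a coloring in $(2k)^k$ colors with no monochromatic isometric copy of $\lambda X$ for any odd integer $\lambda$.
\end{Theorem}

\begin{Corollary}
Let $n\ge k2^{k+1}$. A $k$-point set $X$ is Ramsey if and only if, in every finite coloring of $\R^n$, some color contains isometric copies of all sufficiently large dilates of $X$.
\end{Corollary}

As in~\cite{MS}, we split the set into a uniform part and a nilsequence. Magyar and Sun then study the distribution of the nilsequence with respect to the natural measure on the copies of $\lambda X$. We have no such measure at our disposal, and our nilsequences may be wildly discontinuous. Instead we work with the cone of \emph{all similar} copies, which has a polynomial parametrization. The Ramsey property implies that the values of a nilsequence at the vertices of a copy carry no information about its scale. This allows us to find finitely many similar copies of one common scale that are as well distributed as the whole cone. Adding a large copy in orthogonal directions then reaches any larger scale, and an induction on the degree shows that this can be done without spoiling the distribution.

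We do not expect the exponential bound on the dimension to be close to the truth.

\begin{Conjecture}\label{conj}
For Ramsey sets $X\subset\R^d$, Theorem~\ref{main} holds in a dimension that depends only on $d$.
\end{Conjecture}

From now on, a \emph{copy} is an isometric copy, and a \emph{family} is a non-empty finite multiset. The symbol $\E$ denotes the average over a family or a translation-invariant mean on a countable abelian group. An iterated invariant mean is an invariant mean on the product group. If all invariant means of a function agree, then its averages along any F\o lner sequence converge to their common value.

\section{Preliminaries}

In this section and the next one, $X=\{z_1,\dots,z_k\}$ is a Ramsey set that affinely spans $\R^d$, where $1\le d<k$. We fix a countable real closed field $K\subset\R$ containing its coordinates, and put $n=k2^{k+1}$ and $V=K^n$. Subspaces of $V$ are $K$-subspaces. In contrast, a \emph{polynomial} is always understood over $\Q$: it is a map between $\Q$-vector spaces that is a finite sum of homogeneous components, the one of degree $i$ being the diagonal of an $i$-linear map over $\Q$.

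\subsection{Similar copies of a Ramsey set}

An affine map $Az=x+Lz$ from $K^d$ to $K^m$ is a \emph{similarity of scale} $t(A)=t\ge0$ if $L^{\mathsf T}L=tI$. Thus $A(X)$ is a copy of $\sqrt t\,X$. If the linear parts of two similarities have orthogonal images, then their sum is a similarity, and the scales add up. For a subspace $W\subset V$, let $\Sim(W)$ be the set of similarities with $x\in V$ and $L(K^d)\subset W$. A \emph{parametrization} of a set is a polynomial that maps a countable $\Q$-vector space onto this set and sends $0$ to $0$.

\begin{Lemma}\label{param}
Let $\dim W>d$ and $M\ge1$. Each of the following sets has a parametrization: $K\cdot\SO(W)$, the set of $M$-tuples of linear similarities $K^d\to W$ of equal scale, and $\Sim(W)$.
\end{Lemma}

\begin{proof}
For a tuple $v=(v_i)$ of $2\dim W$ vectors in $W$, put
\[
R(v)=\prod_i\big(|v_i|^2I-2v_iv_i^{\mathsf T}\big),\qquad r(v)=\prod_i|v_i|^2 .
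\]
On $W$, the map $R(v)$ is $r(v)$ times a rotation. By the Cartan--Dieudonn\'e theorem, every rotation occurs with $r(v)\neq0$. So $cR(v)$, where $c\in K$, parametrizes the first set. Fix a linear isometric embedding $\iota:K^d\to W$. Since $\SO(W)$ is transitive on such embeddings, the formula
\[
L_a=c\prod_{b\ne a}r(v^{(b)})\cdot R(v^{(a)})\,\iota,\qquad 1\le a\le M,
\]
parametrizes the second set. For the third one, take $M=1$ and add $x\in V$.
\end{proof}

The next coloring is the device used in~\cite{E1} for non-spherical sets. Its application to discontinuous quadratic forms is due to~\cite{Pal,OAIramsey}.

\begin{Lemma}\label{color}
Let $q_1,\dots,q_k$ be real functions on a set, with $q_1+\dots+q_k=0$. Then this set has a coloring in $(2k)^k$ colors such that no tuple $y_1,\dots,y_k$ with $\sum_jq_j(y_j)\in\frac12+\Z$ is monochromatic.
\end{Lemma}

\begin{proof}
Color $y$ by the $k$ residues $\lfloor 2kq_j(y)\rfloor \bmod 2k$. For a monochromatic tuple, each term of $\sum_j\big(q_j(y_j)-q_j(y_1)\big)=\sum_jq_j(y_j)$ is at distance less than $\frac1{2k}$ from an integer.
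\end{proof}

The following statement is our only use of the Ramsey property.

\begin{Lemma}\label{noscale}
Let $\dim W\ge(s+2)d$, and let $P_1,\dots,P_k$ be polynomials of degree at most $s$ on $W$. Suppose that for some function $\rho$, we have $\sum_jP_j(Az_j)=\rho(t(A))$ for all similarities $A:K^d\to W$. Then $\rho$ is constant.
\end{Lemma}

\begin{proof}
By composing with linear functionals, we may assume that all values are rational. We use induction on $s$, the case $s=0$ being trivial. Let $B:K^d\to W$ be a linear similarity of scale $u$. The polynomials $P_j(\cdot+Bz_j)-P_j$ have degree at most $s-1$. On the orthogonal complement of the image of $B$ in $W$, they satisfy the hypothesis with the function $\rho(t+u)-\rho(t)$. So this function does not depend on $t$, which means that $\rho_0=\rho-\rho(0)$ is additive. Hence $\sum_jP_j(cAz_j)=\rho(0)+c^2\rho_0(t(A))$ for all $c\in\Q$. Comparing the coefficients of $c^2$, we see that the quadratic components $q_j$ of $P_j$ satisfy
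\begin{equation}\label{quad}
\sum_jq_j(Az_j)=\rho_0(t(A)).
\end{equation}

We now extend this identity to all dimensions. Restrict it to an isometric copy of $K^{3d}$ in $W$, and average it over all permutations and sign changes of the coordinates. After that, $q_j(y)=\sum_i\kappa_j(y_i)$ for some functions $\kappa_j$ with $\kappa_j(0)=0$. For a tuple $\mathbf a=(a_1,\dots,a_m)$ of affine functions $K^d\to K$, put
\[
S(\mathbf a)=\sum_{i,j}\kappa_j(a_i(z_j)),\qquad \operatorname{Gram}(\mathbf a)=\sum_i\nabla a_i\,\nabla a_i^{\mathsf T}.
\]
By~\eqref{quad}, we have $S(\mathbf a)=\rho_0(t)$ whenever $m\le3d$ and $\operatorname{Gram}(\mathbf a)=tI$. Every positive semidefinite $d\times d$ matrix over $K$ is the Gram matrix of a $d$-tuple. Thus two tuples of length at most $2d$ with the same Gram matrix can be completed to a multiple of $I$ by the same $d$-tuple, and so they have the same value of $S$. Therefore, any $d+1$ members of a tuple can be replaced with $d$ others without changing $S$ or the Gram matrix. It follows that~\eqref{quad} holds in $K^m$ for every $m$, with $q_j(y)=\sum_{i\le m}\kappa_j(y_i)$. Constant maps $A$ give $\sum_jq_j=0$.

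Suppose that $\rho_0(t)\ne0$ for some $t$. After multiplying by a rational, $\rho_0(t)=\frac12$. Then Lemma~\ref{color} colors every $K^m$ in $(2k)^k$ colors with no monochromatic copy of $\sqrt t\,X$. However, $\sqrt t\,X$ is Ramsey, so by compactness some finite subset of some $\R^m$ has no such coloring. The existence of such a subset of a given size is a first-order statement with parameters in $K$. By the Tarski--Seidenberg theorem, there is one in $K^m$ as well, a contradiction.
\end{proof}

\subsection{Nilsequences on rational vector spaces}

Let $\g$ be a finite-dimensional Lie algebra over $\Q$ with a filtration $\g=\g_1\supset\dots\supset\g_{s+1}=0$ such that $[\g_i,\g_j]\subset\g_{i+j}$. The Baker--Campbell--Hausdorff product makes $G=\g\otimes\R$ a nilpotent group with identity $0$ and with subgroups $G_i=\g_i\otimes\R$. If $\Gamma\subset\g$ is a discrete cocompact subgroup of $G$, then we call $G/\Gamma$ a \emph{nilmanifold of degree $s$}.

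Already a character of $\Q$ need not lift to a homomorphism into $\R$, so we take lifts in an ultrapower. Fix a non-principal ultrafilter on $\mathbb N$, and denote the ultrapowers by $\ns\R$, $\ns\Z$, $\ns\Gamma$, and $\ns G=\g\otimes\ns\R$. We view $G/\Gamma$ as a subset of $\ns G/\ns\Gamma$. The elements of $\ns\Z$ that are divisible by every ordinary positive integer form a $\Q$-vector space $D$. Fix a $\Q$-vector space $C$ such that
\[
\ns\R=C\oplus D .
\]
Since $\Gamma$ contains an additive lattice of $\g$, we have $\g\otimes D\subset\ns\Gamma$.

Let $U$ be a countable $\Q$-vector space. A polynomial $g:U\to\ns G$ is \emph{adapted} if $g(0)=0$ and its component of degree $i$ takes values in $\g_i\otimes\ns\R$ for each $i\ge1$. Adapted polynomials form a group under the pointwise product. A map $\varphi:U\to G/\Gamma$ is a \emph{nilmap} of degree $s$ if $\varphi(u)=g(u)\ns\Gamma$ for an adapted $g$, called its \emph{lift}. For a continuous $F$, we call $F\circ\varphi$ a \emph{nilsequence} of degree $s$. By taking products of nilmanifolds, one sees that these form an algebra. We refer to~\cite{ACS,Can} for nilspaces, which appear only in the next lemma and in Lemma~\ref{structure}.

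\begin{Lemma}\label{lift}
Every nilspace morphism $\varphi:U\to G/\Gamma$ with $\varphi(0)=\Gamma$ is a nilmap. In particular, so is every character of $U$. Moreover, every nilmap has a lift with values in $\g\otimes C$.
\end{Lemma}

\begin{proof}
First, we lift $\varphi$ to $G$ on a finitely generated subgroup $\Lambda\cong\Z^m$ of $U$. Suppose that an adapted $g:\Lambda\to G$ agrees with $\varphi$ in $G/G_i\Gamma$. In $G/G_{i+1}\Gamma$, these two morphisms differ by a polynomial of degree at most $i$ with values in the torus $G_i/G_{i+1}(\Gamma\cap G_i)$. Lift it to a polynomial of the same degree with values in $G_i$ that vanishes at $0$, and multiply $g$ by this lift. After $s$ steps, we get $\varphi=g\Gamma$ on $\Lambda$. Now exhaust $U$ by an increasing sequence of such subgroups and take the ultraproduct of the lifts.

For the last statement, write $\g_i=\mathfrak a_i\oplus\g_{i+1}$, and let $g$ be a lift whose coordinates in $\mathfrak a_1,\dots,\mathfrak a_{i-1}$ lie in $C$. The projection $\gamma$ of $g$ onto $\mathfrak a_i\otimes D$ has degree at most $i$. So it is adapted, and it takes values in $\ns\Gamma$. Hence $g\gamma^{-1}$ is another lift, and it equals $g-\gamma$ modulo $\g_{i+1}\otimes\ns\R$. Do this for $i=1,\dots,s$.
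\end{proof}

For lifts of the latter kind, Leibman's equidistribution theorem~\cite{Lei} takes a linear-algebraic form.

\begin{Lemma}\label{equi}
Let $g:U\to\g\otimes C$ be a polynomial such that $g(0)=0$ and $\varphi(u)=g(u)\ns\Gamma$ lies in $G/\Gamma$ for all $u$. Let $\h\subset\g$ be the smallest subalgebra with $g(U)\subset\h\otimes C$, and put $H=\h\otimes\R$ and $\Omega=H\Gamma/\Gamma$. Then $\varphi(U)\subset\Omega$. Moreover, for every continuous $F$ and every invariant mean, $\E_uF(\varphi(u))$ equals the Haar integral $\int_\Omega F$.
\end{Lemma}

\begin{proof}
The inclusion is clear, so we may assume that $\h=\g$. A \emph{horizontal character} is a linear functional $\eta:\g\to\Q$ that vanishes on $[\g,\g]$ and is integral on $\Gamma$. Fix $F$ and $\varepsilon>0$. By a theorem of Green and Tao~\cite[Theorem~2.9]{GT}, there are a finite set $\Xi$ of non-zero horizontal characters and a constant $B$ with the following property. If $p:\Z\to G$ is a polynomial of degree at most $\deg g$ and $|\E_{1\le m\le N}F(p(m)\Gamma)-\int F|>\varepsilon$, then for some $\eta\in\Xi$ and all $e\ge1$, the $e$-th difference of $\eta\circ p$ at $0$ is within $BN^{-e}$ of an integer.

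Let $\eta\in\Xi$. Its kernel is a proper subalgebra, so $\eta\circ g$ is a non-zero polynomial with values in $C$. Let $e=e_\eta\ge1$ be its degree and $Q_\eta$ be its top component. Choose $u$ such that $Q_\eta(u)\ne0$ for all $\eta\in\Xi$. Since $C\cap D=0$, after dividing $u$ by a suitable integer we have $e!\,Q_\eta(u)\notin\ns\Z$ for all $\eta\in\Xi$. Thus the $e$-th difference of the sequence $m\mapsto\eta(\varphi(v+mu))\in\R/\Z$ is a non-zero constant that does not depend on $v$. By {\L}o\'s's theorem, for $0\le m\le N$ we can write $\varphi(v+mu)=p(m)\Gamma$ with $p$ as above. Therefore, if $N$ is large, then the average of $F(\varphi(v+mu))$ over $1\le m\le N$ is within $\varepsilon$ of $\int F$ for every $v$. It remains to take the mean over $v$.
\end{proof}

A continuous function $F$ on a nilmanifold of degree $s\ge1$ is \emph{vertical} if $F(wy)=\chi(w)F(y)$ for all $w\in G_s$ and $y\in G/\Gamma$, where $\chi$ is a character of the torus $G_s/(\Gamma\cap G_s)$. Finite sums of vertical functions are uniformly dense among continuous ones. We adapt the degree-lowering construction of~\cite[Section~7]{GT}.

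\begin{Lemma}\label{deriv}
A translate of a nilsequence of degree $s$ is a nilsequence of degree $s$. If $\varphi$ is a nilmap of degree $s$, $F$ is vertical, and $a,b\in U$, then $u\mapsto F(\varphi(u+a))\overline{F(\varphi(u+b))}$ is a nilsequence of degree $s-1$.
\end{Lemma}

\begin{proof}
Write $g(a)=w_a\gamma_a$ with $w_a\in G$ and $\gamma_a\in\ns\Gamma$, and put $g_a(u)=w_a^{-1}g(u+a)\gamma_a^{-1}$. Then $g_a(0)=0$ and $\varphi(u+a)=w_ag_a(u)\ns\Gamma$. Neither translation nor multiplication by constants changes the component of degree $i\ge1$ modulo $\g_{i+1}\otimes\ns\R$. So $g_a$ is adapted, which proves the first claim. For the same reason, $(g_a,g_b)$ is adapted to the filtration
\[
\g_i'=\{(x,y)\in\g_i\oplus\g_i:\ x-y\in\g_{i+1}\}.
\]
Its last term $\g_s'$ is the diagonal copy of $\g_s$, and the corresponding subgroup preserves the function $F(w_ay)\overline{F(w_by')}$. Hence this function descends to the quotient nilmanifold of degree $s-1$.
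\end{proof}

\subsection{Structure and uniformity in a system}

A \emph{system} is a measure-preserving action $(T_v)_{v\in V}$ on a standard probability space $(Y,\mu)$. All functions on $Y$ below take values in $[-1,1]$. Write $T_vf=f\circ T_v$ and $\Delta_vf=f\cdot T_vf$. For a tuple $\bH=(H_1,\dots,H_r)$ of subspaces, put
\[
[f]_{\bH}=\E_{h_1\in H_1}\cdots\E_{h_r\in H_r}\int\Delta_{h_1}\cdots\Delta_{h_r}f\,d\mu .
\]
This is the $2^r$-th power of the \emph{box seminorm}, and we recall its standard properties from~\cite{Host,TZ}. It is non-negative, and it depends neither on the means nor on the order of the subspaces. The function $h\mapsto[\Delta_hf]_{\bH}$ is positive definite. The Gowers--Cauchy--Schwarz inequality gives
\begin{equation}\label{gcs}
\Big|\E_{h_1}\cdots\E_{h_r}\int\prod_{\omega\in\{0,1\}^r}T_{\omega\cdot h}f_\omega\,d\mu\Big|^{2^r}\le[f_0]_{\bH}.
\end{equation}
Let $V^{(m)}$ stand for $V$ repeated $m$ times. The \emph{Host--Kra factor} $\mathcal Z_s$ is characterized by the property that $[f]_{V^{(s+1)}}=0$ if and only if the conditional expectation of $f$ on $\mathcal Z_s$ vanishes.

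\begin{Lemma}\label{structure}
In an ergodic system, every $\mathcal Z_s$-measurable function $Y\to[0,1]$ can be approximated in $L^1$ by functions $f_1:Y\to[0,1]$ such that $v\mapsto f_1(T_vy)$ is a nilsequence of degree $s$ for almost every $y$.
\end{Lemma}

\begin{proof}
Candela and Szegedy~\cite[Theorem~5.11]{CS1} proved that $\mathcal Z_s$ is isomorphic to a compact $s$-step nilspace $Z$ on which $V$ acts by continuous translations. Under this isomorphism, the Host--Kra cube measures become the Haar measures of the cube sets $\mathrm{Cu}^m(Z)$, which have full support.

We claim that $\mathrm{Cu}^s(Z)$ is connected. An element $(v,h)$ of the group $V\times V^s$ acts on it by applying $T_{v+\omega\cdot h}$ at the vertex $\omega$. This action is ergodic; the proof in~\cite[Section~3]{HK} applies to every countable abelian group. It is also distal, because translations commute with the structure groups of $Z$. Having a dense orbit, it is therefore minimal. The space of connected components is then a zero-dimensional minimal distal system. If it is not a point, then by Furstenberg's theorem it has a factor that is a minimal rotation on a non-trivial compact abelian group. Factor maps of minimal distal systems are open, so this group is zero-dimensional; see~\cite{Aus} for both facts. Thus the divisible group $V\times V^s$ maps onto a non-trivial finite group, which is impossible.

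The nilspace $Z$ is an inverse limit of factors $Z'$ of finite rank~\cite[Theorem~4]{ACS}. So we can take for $f_1$ a continuous function on one of them. The set $\mathrm{Cu}^s(Z')$ is connected, being an image of $\mathrm{Cu}^s(Z)$. A compact $s$-step nilspace of finite rank with this property is toral~\cite{CS2}, and so it is a nilmanifold filtered by connected groups~\cite[Theorem~7]{ACS}. Passing to the universal cover of the group, we see that $Z'$ is a nilmanifold of degree $s$ in our sense, with any prescribed base point. The orbit of a point of $Z$ projects to a nilspace morphism $V\to Z'$, and Lemma~\ref{lift} applies.
\end{proof}

An \emph{$r$-frame} is a tuple of $r$ mutually orthogonal subspaces of $V$, each of dimension $d+1$. The next lemma is a concatenation result in the spirit of~\cite{TZ}. Its Cauchy--Schwarz step is taken from the work of Kravitz, Kuca, and Leng~\cite{KKL}.

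\begin{Lemma}\label{frames}
For $1\le r\le k$ and $m=2^r-1$, there is a $c\in(0,1]$ with the following property. For every $\varepsilon>0$, there is a family of $r$-frames such that $\E_{\bH}[f]_{\bH}\le[f]_{V^{(m)}}^{\,c}+\varepsilon$ for every system and every $f$.
\end{Lemma}

\begin{proof}
In a subspace $W$ of dimension at least $d+1$, choose $M$ subspaces $H$ of dimension $d+1$ such that any $\dim W$ of them span $W$. For instance, let them pass through distinct points of a moment curve. A non-trivial character of $W$ is trivial on fewer than $n$ of them. Since $[f]_H$ is the spectral mass of $f$ on the characters trivial on $H$, we get
\begin{equation}\label{enlarge}
\E_H[f]_H\le[f]_W+n/M.
\end{equation}
With $W=V$, this settles the case $r=1$.

Now take a family that works for some $r<k$ and $\varepsilon$. Let $\bH,\bH'$ be independent random members of it, and let $W,W'$ be the orthogonal complements of their spans. Both have dimension at least $n-k^2\ge n/2$. A rotated family works equally well, because the inequality holds in all systems. So by taking the union of many rotated families in general position, we may assume that $W+W'=V$ with probability at least $1-\varepsilon$. Such rotations exist over $K$: we only need finitely many non-zero polynomials in the parameters from Lemma~\ref{param} not to vanish.

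Extend each frame $\bH$ by each of the subspaces $H\subset W$ from~\eqref{enlarge}, with $M\ge n/\varepsilon$. Applying~\eqref{enlarge} to the functions $\Delta_{h_1}\cdots\Delta_{h_r}f$, we bound the average over the resulting $(r+1)$-frames by $\sigma+\varepsilon$, where $\sigma=\E_{\bH}[f]_{\bH,W}$. For $u\in W$, let $F_{\bH,u}$ be the weak mean of $\prod_{\omega\ne0}T_{\omega\cdot h}\Delta_uf$ over $h\in H_1\times\dots\times H_r$. Then
\[
\sigma=\int f\cdot\E_{\bH}\E_{u\in W}\big(T_uf\cdot F_{\bH,u}\big)\,d\mu,
\qquad\text{so}\qquad
\sigma^2\le\E_{\bH,\bH'}\E_{u\in W}\E_{u'\in W'}\int T_uf\cdot T_{u'}f\cdot F_{\bH,u}F_{\bH',u'}\,d\mu .
\]
The last integral has the form~\eqref{gcs} for the $2r$ subspaces $\bH,\bH'$, with $f_0=T_uf\cdot T_{u'}f$ and with the constant $1$ at all unused vertices. By H\"older's inequality,
\[
\sigma^{2\cdot4^r}\le\E_{\bH,\bH'}\E_u\E_{u'}[\Delta_{u-u'}f]_{\bH,\bH'}
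=\E_{\bH,\bH'}[f]_{\bH,\bH',W+W'}\le\E_{\bH,\bH'}[f]_{\bH,\bH',V}+\varepsilon .
\]
Apply the induction hypothesis to the iterated differences of $f$, first for $\bH$ and then for $\bH'$. By the concavity of $x^c$, the right-hand side is at most $\big([f]_{V^{(2m+1)}}^{\,c}+\varepsilon\big)^c+2\varepsilon$. As $\varepsilon$ is arbitrary, the lemma holds for $r+1$ with the exponent $c^2/(2\cdot4^r)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We begin with the structured part. For a nilmap $\varphi:V\to G/\Gamma$ and an affine map $A:K^d\to V$, put
\[
\varphi^X(A)=\big(\varphi(Az_1),\dots,\varphi(Az_k)\big).
\]
Let $\cN_s$ be the set of functions $\Phi=F\circ\varphi^X$, where $\varphi$ has degree $s$ and $F$ is continuous on $(G/\Gamma)^k$. This is an algebra that contains $\cN_{s-1}$ and is closed under conjugation. By Lemma~\ref{deriv}, it is also closed under the shifts $A\mapsto A+B$. The algebra $\cN_0$ consists of the constants.

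Take a lift $g$ of $\varphi$ with values in $\g\otimes C$, and define $g^X$ in the same way. Given $W$ with $\dim W>d$, let $\mathfrak p\subset\g^k$ be the smallest $\Q$-subspace such that $g^X(\Sim(W))\subset\mathfrak p\otimes C$. Let $\h$ be the subalgebra that it generates, and put $H=\h\otimes\R$ and $\Omega=H\Gamma^k/\Gamma^k$. By Lemma~\ref{equi}, we have $\varphi^X(\Sim(W))\subset\Omega$, and the mean of $\Phi$ along \emph{any} parametrization of $\Sim(W)$ equals $\int_\Omega F$. We denote this number by $m_W(\Phi)$.

Our first observation is that two similar copies behave independently even if their scales are forced to coincide.

\begin{Proposition}\label{indep}
Let $\dim W\ge(s+2)d$ and $\Phi\in\cN_s$. Suppose that $\mathcal P\subset\Sim(W)^2$ contains all pairs of equal scale. Then the mean of $\Phi(A)\overline{\Phi(B)}$ along any parametrization of $\mathcal P$ equals $|m_W(\Phi)|^2$.
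\end{Proposition}

\begin{proof}
Let $\alpha,\beta:\g^k\to\Q$ be linear functionals such that $\alpha(g^X(A))+\beta(g^X(B))=0$ on $\mathcal P$. Then for $A\in\Sim(W)$, the value $\alpha(g^X(A))$ depends only on $t(A)$. It has the form $\sum_jP_j(Az_j)$ with polynomials $P_j$ of degree at most $s$, so it is constant by Lemma~\ref{noscale}. Taking $A=0$ shows that this constant is zero. Hence $\alpha$ vanishes on $\mathfrak p$, and similarly so does $\beta$. Therefore, the smallest rational subspace that carries all the pairs $(g^X(A),g^X(B))$ is $\mathfrak p\oplus\mathfrak p$. It generates $\h\oplus\h$, so by Lemma~\ref{equi} the mean is the integral of $F\otimes\overline F$ over $\Omega\times\Omega$.
\end{proof}

The next statement is the core of the proof.

\begin{Proposition}\label{allscales}
Let $\dim W\ge(2s+2)d$, $\Phi_1,\dots,\Phi_p\in\cN_s$, and $\varepsilon>0$. For every sufficiently large $t\in K$, there is a family $\mathcal A\subset\Sim(W)$ of similarities of scale $t$ such that
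\[
\big|\E_{A\in\mathcal A}\,\E_{x\in V}\,\Phi_i(x+A)-m_W(\Phi_i)\big|\le\varepsilon\qquad\text{for all } i.
\]
\end{Proposition}

\begin{proof}
We use induction on $s$. For $s=0$, any one similarity of scale $t$ will do, so let $s\ge1$. First, we reduce to the case when each $\Phi=\Phi_i$ satisfies
\begin{equation}\label{reduced}
|\Phi|\le1,\qquad m_W(\Phi)=0,\qquad \Phi(\cdot+B)\overline{\Phi(\cdot+B')}\in\cN_{s-1}\ \text{ for all affine } B,B'.
\end{equation}
The statement is stable under linear combinations and uniform approximation. So we may assume that $\Phi=F\circ\varphi^X$, where $F(y_1,\dots,y_k)=\prod_jF_j(y_j)$ with vertical $F_j$. Then $F$ transforms by a character $\chi$ under the torus $\mathbb T=(G_s/(\Gamma\cap G_s))^k$. This torus commutes with $H$, and $\Omega$ is an orbit of $H$. Hence each $w\in\mathbb T$ either moves $\Omega$ to a disjoint set or preserves it together with its Haar measure.

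If $\chi(w)\ne1$ for some $w$ preserving $\Omega$, then $\int_\Omega F=0$, and the last condition in~\eqref{reduced} follows from Lemma~\ref{deriv}. Otherwise, $F|_\Omega$ factors through the projection to $(G/G_s\Gamma)^k$. By the Tietze extension theorem, $\Phi$ then agrees on $\Sim(W)$ with a member of $\cN_{s-1}$. We replace $\Phi$ with this member and subtract its mean. In both cases, we get~\eqref{reduced} after multiplying by a constant.

Split $W$ into orthogonal subspaces $W_0$ and $W_1$ with $\dim W_1=2d$, and fix $M>2p/\varepsilon^2$. Let $\theta$ be a parameter that describes, by Lemma~\ref{param}, a map $R\in K\cdot\SO(W)$, linear similarities $L_1,\dots,L_M:K^d\to W_1$ of equal scale, and points $x_1,\dots,x_M\in V$. Let $\theta'$ describe a linear similarity $L:K^d\to W_0$ and a point $x\in V$. Put
\[
B_a=x_a+RL_a,\qquad \Psi_\theta(A)=\sum_{i=1}^p\big|\E_{1\le a\le M}\,\Phi_i(A+B_a)\big|^2 .
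\]
By~\eqref{reduced}, we have $\Psi_\theta\in\cN_{s-1}$ for each $\theta$.

Fix $a\ne b$. As $(\theta,\theta')$ varies, the pair $(x+RL+B_a,\ x+RL+B_b)$ stays in $\Sim(W)^2$. Already for $x=0$ and $L=0$, it runs through all pairs of equal scale. Indeed, the images of the two linear parts span at most $2d$ dimensions, so they lie in $RW_1$ for some rotation $R$. Thus Proposition~\ref{indep} shows that all off-diagonal terms have mean zero, and
\[
\E_\theta\,\E_{\theta'}\,\Psi_\theta(x+RL)\le p/M<\varepsilon^2/2 .
\]
The parameters $\theta$ with $R=0$ form a finite union of proper subspaces, which has mean zero. So we can fix a $\theta$ with $R\ne0$ for which the inner mean is less than $\varepsilon^2/2$. For this $\theta$, the map $\theta'\mapsto x+RL$ parametrizes $\Sim(RW_0)$, and so the inner mean equals $m_{RW_0}(\Psi_\theta)$.

Let $t_1$ be the common scale of $B_1,\dots,B_M$. Since $\dim RW_0\ge2sd$, the induction hypothesis applies to $\Psi_\theta$. For every large $t$, it gives a family $\mathcal A'\subset\Sim(RW_0)$ of scale $t-t_1$ such that $\E_{A\in\mathcal A'}\E_x\Psi_\theta(x+A)\le\varepsilon^2$. The subspaces $RW_0$ and $RW_1$ are orthogonal, so
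\[
\mathcal A=\{A+B_a:\ A\in\mathcal A',\ 1\le a\le M\}
\]
consists of similarities of scale $t$. By the Cauchy--Schwarz inequality, it is the desired family.
\end{proof}

To discard the uniform part, we reserve a few more dimensions.

\begin{Proposition}\label{uniform}
Let $s=2^k-2$, and let $u$ be a function on a system such that $[u]_{V^{(s+1)}}=0$. For all $N$ and $\varepsilon>0$, there are a subspace $U\subset V$ of dimension $k(d+1)$ and a family $\mathcal L$ of linear similarities $K^d\to U$ of equal scale such that
\[
\Big|\E_{L\in\mathcal L}\int\prod_{i=1}^kT_{\ell Lz_i}u_i\,d\mu\Big|\le\varepsilon
\]
whenever $\ell\in\{1,\dots,N\}$, all $|u_i|\le1$, and some $u_j$ is a translate of $u$.
\end{Proposition}

\begin{proof}
Put $\eta=\varepsilon^{2^k}/(k+1)$. By Lemma~\ref{frames}, there is a $k$-frame with $[u]_{H_1,\dots,H_k}\le\eta$. Let $U$ be its span. We will choose a family $\mathcal L_i$ of linear similarities $K^d\to H_i$ of equal scale for each $i$, and take $\mathcal L=\mathcal L_1+\dots+\mathcal L_k$.

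Given $j$ and $\ell$, put $z_i'=z_i$ for $i\ne j$, and let $z_j'$ be any point of $X$ other than $z_j$. Translate the integrand by $-\ell\sum_iL_iz_i'$, where $L_i\in\mathcal L_i$. For $i\ne j$, its $i$-th factor no longer depends on $L_i$. So one application of the Cauchy--Schwarz inequality for each $L_i$ bounds the $2^k$-th power of our average by
\begin{equation}\label{box}
\E\int\Delta_{h_1}\cdots\Delta_{h_k}u\,d\mu,\qquad h_i=(L_i-L_i')w_i,\quad w_i=\ell(z_j-z_i')\ne0,
\end{equation}
where all $L_i,L_i'\in\mathcal L_i$ are independent.

Consider a positive definite function $P$ on $H_i$ with $P(0)\le1$ and spectral measure $\nu$, and a non-zero $w\in K^d$. For a tuple $J_1,\dots,J_M:K^d\to H_i$ of linear similarities of equal scale, we have
\begin{equation}\label{excess}
\E_{a,b}\,P\big((J_a-J_b)w\big)-\E_{h\in H_i}P(h)=\int_{\xi\ne1}\big|\E_a\,\xi(J_aw)\big|^2\,d\nu(\xi).
\end{equation}
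Parametrize such tuples by Lemma~\ref{param}. For $a\neq b$, the vector $(J_a-J_b)w$ takes all values in $H_i$. So if $\xi\ne1$, then $\xi((J_a-J_b)w)$ is not constant, and its mean is zero by Lemmas~\ref{lift} and~\ref{equi} applied to the circle. By dominated convergence, the F\o lner averages of~\eqref{excess} tend to a limit that is at most $1/M$. Since~\eqref{excess} is non-negative, for large $M$ a single tuple makes it at most $\eta$ for any prescribed finite set of pairs $(P,w)$.

Choose $\mathcal L_1,\dots,\mathcal L_k$ in this way one by one. At step $i$, use the vectors $w_i$ and the functions
\[
P(h)=\E_{h_1,\dots,h_{i-1}}\big[\Delta_h\Delta_{h_1}\cdots\Delta_{h_{i-1}}u\big]_{H_{i+1},\dots,H_k}
\]
for all $j$ and $\ell$. Here $h_1,\dots,h_{i-1}$ are distributed as in~\eqref{box}, and for $i=k$ the bracket denotes the integral. Each step replaces the mean over $H_i$ with the average over $h_i$ at a cost of at most $\eta$. Hence~\eqref{box} is at most $(k+1)\eta$.
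\end{proof}

We are ready to prove the theorem. The case $k=1$ is trivial. Suppose that $d^*(E)>\alpha>0$, but $E$ contains no copy of $\lambda X$ for all $\lambda$ in an unbounded sequence $\Lambda$. Choose the field $K$ so that it contains $\Lambda$, and view $V$ as a subset of the ambient space.

Each set of a F\o lner sequence in $V$ has a translate in the ambient space in which $E$ has proportion at least $\alpha$. So Furstenberg's correspondence principle gives a shift-invariant probability measure $\mu$ on $Y=\{0,1\}^V$ such that $f(y)=y(0)$ has integral at least $\alpha$, and almost every $y$ indicates a set with no copy of $\lambda X$ for $\lambda\in\Lambda$. By passing to a component, we may assume that $\mu$ is ergodic. For a linear map $L:K^d\to V$, put
\[
c_f(L)=\int\prod_{j=1}^kT_{Lz_j}f\,d\mu .
\]
Then $c_f(L)=0$ whenever $L$ is a similarity of scale $\lambda^2$ with $\lambda\in\Lambda$.

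By the multidimensional Szemer\'edi theorem~\cite{FK} in its uniform version~\cite{BHMP}, there are $N$ and $\delta>0$, depending only on $\alpha$ and $k$, such that
\begin{equation}\label{szem}
\E_{1\le\ell\le N}\,c_{f'}(\ell L)\ge\delta
\end{equation}
for every linear $L$ and every $f':Y\to[0,1]$ with integral at least $\alpha/2$. Put $s=2^k-2$ and $\varepsilon=\min\{\alpha/2,\ \delta/(2k+2)\}$. Let $f_0$ be the conditional expectation of $f$ on $\mathcal Z_s$, and take $f_1$ from Lemma~\ref{structure} with $\|f_0-f_1\|_1\le\varepsilon$. Apply Proposition~\ref{uniform} to $u=f-f_0$ to get a subspace $U$ and a family $\mathcal L$ of some scale $t_0$. Replacing $f$ with $f_0$ and then with $f_1$, one factor at a time, we obtain
\begin{equation}\label{compare}
\big|\E_{L\in\mathcal L}\,c_f(\ell L+L')-\E_{L\in\mathcal L}\,c_{f_1}(\ell L+L')\big|\le2k\varepsilon
\end{equation}
for all $\ell\le N$ and all linear $L':K^d\to V$.

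There are only countably many linear maps $L'$. So by the mean ergodic theorem and a diagonal choice of a F\o lner subsequence, there is a $y\in Y$ for which the functions
\[
\Phi_\ell(A)=\E_{L\in\mathcal L}\prod_{j=1}^kf_1\big(T_{Az_j+\ell Lz_j}\,y\big)
\]
belong to $\cN_s$ and satisfy $\E_x\Phi_\ell(x+L')=\E_{L\in\mathcal L}\,c_{f_1}(\ell L+L')$ for all $\ell$ and $L'$.

Put $W=U^\perp$, and note that
\[
\dim W\ge k2^{k+1}-k^2\ge(2^{k+1}-2)(k-1)\ge(2s+2)d.
\]
Let $L'$ run through a parametrization of the linear similarities $K^d\to W$. For each $\ell$, the map $x+\ell L'$ parametrizes $\Sim(W)$, and therefore
\[
m_W(\Phi_\ell)=\E_{L'}\,\E_{L\in\mathcal L}\,c_{f_1}\big(\ell(L+L')\big).
\]
By~\eqref{szem}, we can fix an $\ell\le N$ with $m_W(\Phi_\ell)\ge\delta$. Let $\lambda\in\Lambda$ be large. Proposition~\ref{allscales} gives a linear similarity $L':K^d\to W$ of scale $\lambda^2-\ell^2t_0$ such that $\E_{L\in\mathcal L}\,c_{f_1}(\ell L+L')\ge\delta-\varepsilon$. By~\eqref{compare}, we have $c_f(\ell L+L')>0$ for some $L\in\mathcal L$. However, $U$ and $W$ are orthogonal, so $\ell L+L'$ is a similarity of scale $\lambda^2$. This contradiction completes the proof.\qed

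\section{Proof of Theorem~\ref{converse}}

Let $X=\{z_1,\dots,z_k\}$ affinely span $\R^d$. We use the characterization from~\cite[Theorem~1.1 and Proposition~2.1]{OAIramsey} in the form stated in~\cite[Theorem~2]{Sag}. It says that $X$ is Ramsey if and only if there are finitely many rationals $c_i$ and affine functions $a_i:\R^d\to\R$ such that
\[
\sum_ic_i\,a_i(z_j)\otimes a_i(z_j)=0\ \text{ in }\R\otimes_\Q\R\ \text{ for all } j,
\qquad\text{and}\qquad\sum_ic_i\,\nabla a_i\nabla a_i^{\mathsf T}=I.
\]
Thus, if $X$ is not Ramsey, then $(0,\dots,0,I)$ is not in the $\Q$-span of the tuples
\[
\big(a(z_1)\otimes a(z_1),\ \dots,\ a(z_k)\otimes a(z_k),\ \nabla a\nabla a^{\mathsf T}\big).
\]
Separating it from this span, we find $\Q$-linear functionals $\beta_1,\dots,\beta_k$ and $\psi$ such that $\psi(I)=\frac12$ and
\[
\sum_j\beta_j\big(a(z_j)\otimes a(z_j)\big)=\psi\big(\nabla a\nabla a^{\mathsf T}\big)
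\]
for every affine function $a$. For $y\in\R^n$, put $q_j(y)=\sum_i\beta_j(y_i\otimes y_i)$. Constant functions $a$ show that $\sum_jq_j=0$. Every copy of $\lambda X$ in $\R^n$ is the image of $X$ under a similarity $A$ of scale $\lambda^2$. If $\lambda$ is an odd integer, then summing over the coordinates of $A$ gives $\sum_jq_j(Az_j)=\psi(\lambda^2I)=\lambda^2/2\in\frac12+\Z$. Now Lemma~\ref{color} provides the desired coloring.\qed

\section{Concluding remarks}

We close with the limits of the method and a few related questions.

\medskip\noindent\textbf{Smaller dimensions.} Our proof spends $2d$ dimensions on each degree of the nilsequence, and the exponential bound on the degree comes only from Lemma~\ref{frames}. A sharper form of that lemma would improve Theorem~\ref{main} directly. Conjecture~\ref{conj} needs another idea, since Proposition~\ref{uniform} already uses one orthogonal subspace for each point of $X$. In particular, our argument says nothing about colorings of the plane itself.

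\medskip\noindent\textbf{The number of exceptional scales.} The threshold $\lambda_0$ must depend on the coloring, as one sees by rescaling. For measurable sets, the number of well-separated exceptional scales can be bounded in terms of $X$ and the density, see~\cite[Theorem~2.1]{MS}. Our proof gives no such bound for arbitrary colorings, and we do not know whether there is one.

\medskip\noindent\textbf{Sets that are not Ramsey.} For these sets, Proposition~\ref{indep} fails because some polynomials do detect the scale. It would be interesting to describe the sets of scales at which such a configuration can be avoided simultaneously by one finite coloring.

\medskip\noindent\textbf{Other norms.} Theorem~\ref{main} has no max-norm analogue. All finite sets are Ramsey in that norm~\cite{KS}, yet coloring a point by the parities of the integer parts of its coordinates avoids every odd distance. In the max-norm plane, a two-coloring from~\cite{NS} even avoids all non-degenerate triangles with integer sides and odd perimeter at once. We used the Euclidean structure both to parametrize similar copies and to add their scales. Which other norms share the conclusion of Theorem~\ref{main}?

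\end{document}
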